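\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\hR}{\widehat R}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Superballistic transport of a quantum particle\\ in a Markovian random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

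\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on $\R^d$, $d\ge1$, with a stationary Gaussian potential which is smooth in space and evolves in time as an Ornstein--Uhlenbeck process. The strength of the potential is fixed and arbitrary. We prove that, on average over the potential, the momentum grows like $t^{1/4}$, and the position like $t^{9/8}$ if $d\ge2$ and like $t^{5/4}$ if $d=1$. We identify their joint limit law. For $d\ge 2$, these are the exponents predicted by Golubovi\'c, Feng and Zeng. The proof combines weighted energy estimates with perturbed test functions, in which the correctors for the noise are composed with a corrector for the direction of motion.
\end{abstract}

\section{Introduction}

A wave travelling through a medium which fluctuates in time exchanges energy with that medium. The basic model for this effect is the Schr\"odinger equation
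\begin{equation}\label{eq:schr}
i\partial_t\psi_t=-\tfrac12\Delta\psi_t+V(t,x)\psi_t,\qquad x\in\R^d,
\end{equation}
with a deterministic initial condition $\psi_0$. Here $V$ is a centered Gaussian field with covariance
\begin{equation}\label{eq:cov}
\E[V(t,x)V(s,y)]=e^{-|t-s|}R(x-y).
\end{equation}
We are interested in the behavior of $\psi_t$ as $t\to\infty$, for a fixed function $R$. The equation contains no small parameter.

We show that the averaged law of the momentum, divided by $t^{1/4}$, converges to the law with density proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\frac{|v|^4}{16R(0)}\Big),
\end{equation}
and that the position, divided by $t^{9/8}$ if $d\ge2$ and by $t^{5/4}$ if $d=1$, has a nondegenerate limit law. Transport is therefore faster than ballistic in every dimension. Precise statements are given in Theorems~\ref{thm:law} and~\ref{thm:moments}.

The exponents can be guessed from two mechanisms. First, the energy of a fast particle changes by an amount of order one per unit time, with almost no bias. It is thus of order $t^{1/2}$, and a momentum of size $\lambda$ is reached at time $\lambda^4$. Second, if $d\ge2$, the direction of such a particle is forgotten after the shorter time $\lambda^3$. The position then diffuses with a coefficient of order $\lambda^2\cdot\lambda^3$, and covers a distance $(\lambda^4\lambda^5)^{1/2}=t^{9/8}$.

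In physics, the laws $t^{1/2}$ for the kinetic energy and $t^{9/8}$ for the displacement in dimension $d\ge2$ were predicted by Golubovi\'c, Feng and Zeng~\cite{GFZ}, for classical and quantum particles. Rosenbluth~\cite{Ros} observed that other exponents are to be expected when the covariance is smooth in time, which~\eqref{eq:cov} is not. For the classical problem we refer to~\cite{KP,ADLP,SD}.

Rigorous results on the quantum problem concern four other situations.
\begin{itemize}
\item On the lattice, the kinetic energy is bounded. After the works~\cite{Pil,Tch}, Kang and Schenker~\cite{KS} proved that transport in a Markovian potential is diffusive; see also~\cite{Sch}.
\item If $V$ is white in time, the averaged density matrix solves a closed equation, and the mean square displacement grows like $t^3$~\cite{JK,FLM,HKOS}.
\item If $V$ is weak, the averaged Wigner function converges to the solution of a linear Boltzmann equation, on the kinetic time scale~\cite{BPR,PV}.
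\item On the circle, for a potential $x\mapsto V_0(x)$ multiplied by a scalar Markov process and by a small coupling constant, Erdo\u gan, Killip and Schlag~\cite{EKS} proved that the $H^s$ norm grows like $t^{s/4}$. This is the closest earlier result.
\end{itemize}
As far as we know, for a stationary potential on $\R^d$ with a positive correlation time, neither exponent had been established in any dimension, even at small coupling.

Our method starts from an idea of Br\'ehier and Rakotonirina-Ricquebourg~\cite{BR}. They treat a kinetic equation with two fast mechanisms, collisions and a Markovian driving process, which act on different time scales. Their perturbed test function, in the tradition of~\cite{PSV}, contains correctors for each mechanism and also a \emph{mixed} corrector, which solves the Poisson equation of one mechanism with data produced by the corrector of the other. (For another recent two-scale problem solved with correctors, see~\cite{DH}.) The Wigner transform of~\eqref{eq:schr} is a kinetic equation driven by an Ornstein--Uhlenbeck process. At momentum $\lambda$ it also has two fast mechanisms: the potential is renewed in time $1$, and the direction in time $\lambda^3$. We use the test function
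\[
\phi+\phi'+C_1\phi+C_2\phi+C_1\phi'+C_2\phi',
\]
where $\phi'$ is the corrector for the direction and $C_1,C_2$ produce the correctors for the noise. The mixed term $C_1\phi'$ has the same size as $C_1\phi$.

The other main task is an a priori estimate valid from the initial time on, since the particle starts with a momentum of order one, where no expansion is available. As in~\cite{BR}, we modify the norm so as to cancel the most dangerous random term. We work in the augmented space of Pillet~\cite{Pil} and Kang and Schenker~\cite{KS}, written in terms of Wiener chaos as is customary in the theory of~\cite{KLO}. Decay comes from the hypocoercive functional of~\cite{DMS}, combined with Nash's argument~\cite{Nash} as in~\cite{BDMMS}.

Section~\ref{sec:setting} gives the assumptions, and Section~\ref{sec:results} the main results. In Section~\ref{sec:description} we state the auxiliary results and deduce the theorems from them. The auxiliary results are proved in Section~\ref{sec:proofs}.

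\section{Setting}\label{sec:setting}

\subsection{Notation}

Inner products $(\cdot,\cdot)$ are antilinear in the first argument. We write $\widehat\psi$ for the unitary Fourier transform, $X$ for multiplication by $x$, $P=-i\nabla$, and $\jap p=(1+|p|^2)^{1/2}$. The Laplace--Beltrami operator $\Delta_S$ acts on the direction $p/|p|$. For $k\in\R^d$, set
\[
\delta_kf(p)=f(p+k/2)-f(p-k/2).
\]
Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $d$, $R$, $\psi_0$ and on fixed test functions and exponents. They never depend on the variables $t,\lambda,\xi$ used below.

\subsection{Assumptions on the potential}

\begin{assumption}\label{ass}
The field $V$ is real, centered, Gaussian and continuous, with covariance~\eqref{eq:cov}. Moreover $R(x)=\int e^{ik\cdot x}\hR(k)\,dk$, where $\hR\in C_c^\infty(\R^d)$ is nonnegative, depends only on $|k|$, and satisfies $\hR(0)>0$.
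\end{assumption}

This assumption is in force throughout. Any other correlation time is reduced to $1$ by a parabolic change of scale. We set $r=\hR^{1/2}$ and
\[
\sigma^2=R(0),\qquad \kappa=\pi\int_{\R^{d-1}}|k'|^2\hR(0,k')\,dk'\quad(d\ge2).
\]
Both constants are positive. We use the spectral representation $V(t,x)=\int e^{ik\cdot x}\widehat V(t,dk)$, for which
\begin{equation}\label{eq:spectral}
\E[\widehat V(t,dk)\widehat V(s,dk')]=e^{-|t-s|}\hR(k)\,\delta(k+k')\,dk\,dk'.
\end{equation}

Since $V$ is unbounded, the solution of~\eqref{eq:schr} is defined by truncation. Let $\chi\in C_c^\infty(\R^d;[0,1])$ be equal to $1$ near the origin.

\begin{proposition}\label{prop:wp}
Let $\psi_0\in L^2(\R^d)$. As $j\to\infty$, the solution of~\eqref{eq:schr} with potential $\chi(x/j)V(t,x)$ converges in mean square, in $L^2(\R^d)$, to the sum $\psi_t$ of the Dyson series of~\eqref{eq:schr}. In particular $\norm{\psi_t}=\norm{\psi_0}$ almost surely. If $\psi_0$ is a Schwartz function, the series converges in mean square for every Schwartz seminorm, locally uniformly in $t$.
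\end{proposition}

\section{Main results}\label{sec:results}

\subsection{Description of the limit problem}

Let $b$ be a Bessel process of dimension $d/2$, started from $0$ and instantaneously reflected at $0$ when $d<4$; see~\cite[Chapter XI]{RY}. Define the limit speed $\varrho_s\ge0$ by
\[
\tfrac12\varrho_s^2=\sqrt2\,\sigma\,b_s.
\]

\begin{definition}\label{def:limit}
If $d=1$, let $v_s=\pm\varrho_s$, with independent symmetric signs on the excursions of $\varrho$, and set
\[
\beta=5,\qquad \mathbf v=v_1,\qquad \mathbf x=\int_0^1v_s\,ds.
\]
If $d\ge2$, let $\Theta$ be uniform on the unit sphere and let $Z$ be a standard Gaussian vector, with $b,\Theta,Z$ independent, and set
\[
\beta=\frac92,\qquad \mathbf v=\varrho_1\Theta,\qquad \mathbf x=\Big(\frac2{d\kappa}\int_0^1\varrho_s^5\,ds\Big)^{1/2}Z.
\]
\end{definition}

The density of $b_1$ is proportional to $y^{d/2-1}e^{-y^2/2}$, so the density of $\mathbf v$ is proportional to~\eqref{eq:density}. The generator of $v_s$ (if $d=1$), or of $\varrho_s$ acting on radial functions (if $d\ge2$), is
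\[
\cG\phi=\sigma^2\operatorname{div}\big(|v|^{-2}\nabla\phi\big).
\]
Let $\mathsf H=L^2(\R)$ if $d=1$, and let $\mathsf H$ be the radial subspace of $L^2(\R^d)$ if $d\ge2$. The Dirichlet form of this one-dimensional diffusion is
\[
\mathfrak a(u)=\sigma^2\int|v|^{-2}|\nabla u|^2\,dv,\qquad \mathsf V=\{u\in\mathsf H\cap H^1_{\rm loc}(\R^d):\mathfrak a(u)<\infty\};
\]
see~\cite{FOT}. Let $\cT$ be the set of functions in $\mathsf H\cap C_c^\infty(\R^d)$ which are constant near the origin. It is dense in $\mathsf V$: one cuts off at infinity, replaces the derivative by $0$ near the origin, and mollifies. The law of the diffusion on path space depends continuously on its starting point.

\subsection{Convergence results}

\begin{theorem}\label{thm:law}
Let $d\ge1$, and let $\psi_0\in L^2(\R^d)$ with $\norm{\psi_0}=1$. For all $\eta,y\in\R^d$,
\[
\E\Big(\psi_t,\exp\Big[-i\Big(\frac{\eta\cdot X}{t^{\beta/4}}+\frac{y\cdot P}{t^{1/4}}\Big)\Big]\psi_t\Big)\xrightarrow[t\to\infty]{}\E\,e^{-i(\eta\cdot\mathbf x+y\cdot\mathbf v)}.
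\]
In particular, under the probability measure $\E|\psi_t(x)|^2dx$, the variable $t^{-\beta/4}x$ converges in law to $\mathbf x$. Under $\E|\widehat\psi_t(p)|^2dp$, the variable $t^{-1/4}p$ converges in law to $\mathbf v$.
\end{theorem}

\begin{theorem}\label{thm:moments}
Assume in addition that $\psi_0$ is a Schwartz function.
\begin{enumerate}
\item[(i)] For every $a\ge0$,
\[
t^{-a/4}\,\E\int|p|^a|\widehat\psi_t(p)|^2dp\xrightarrow[t\to\infty]{}(16\sigma^2)^{a/4}\,\frac{\Gamma((d+a)/4)}{\Gamma(d/4)}.
\]
\item[(ii)] For every $a\ge0$ if $d=1$, and for every $a\in[0,2)$ if $d\ge2$,
\[
t^{-a\beta/4}\,\E\int|x|^a|\psi_t(x)|^2dx\xrightarrow[t\to\infty]{}\E|\mathbf x|^a.
\]
\item[(iii)] If $d\ge2$, then for every $\epsilon>0$ and all large $t$,
\[
t^{9/4}\lesssim\E\int|x|^2|\psi_t(x)|^2dx\lesssim t^{9/4+\epsilon}.
\]
\end{enumerate}
\end{theorem}

\subsection{Discussion}

With $a=2s$, part (i) gives the exact asymptotics of all Sobolev norms in mean square. The exponent is the one found on the circle in~\cite{EKS}. Here there is no restriction on the dimension or on the coupling. The limit law of the momentum depends on the potential only through its variance. The spatial structure of the potential appears only in the constant $\kappa$.

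The theorems have the following limitations. They concern averages over the potential, and make no almost sure claim. They use the Markov property in time, so they say nothing about covariances which are smooth in time. Finally, if $d\ge2$, we determine the exponent of the mean square displacement but not its prefactor.

\section{Description of the proof}\label{sec:description}

Until further notice, $\psi_0$ is a Schwartz function with $\norm{\psi_0}=1$.

\subsection{The kinetic equation in the augmented space}

The Fourier transform in $x$ of the Wigner function is
\[
W_t(\xi,p)=\widehat\psi_t(p+\xi/2)\,\overline{\widehat\psi_t(p-\xi/2)}.
\]
It satisfies $\int|W_t(\xi,p)|dp\le1$ and
\begin{equation}\label{eq:weyl}
\int e^{-iy\cdot p}W_t(\xi,p)\,dp=(\psi_t,e^{-i(\xi\cdot X+y\cdot P)}\psi_t).
\end{equation}
In terms of $W$, equation~\eqref{eq:schr} becomes the stochastic kinetic equation
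\begin{equation}\label{eq:wigner}
\partial_tW_t(\xi,p)+i\xi\cdot p\,W_t(\xi,p)=i\int\widehat V(t,dk)\,\delta_kW_t(\xi-k,p).
\end{equation}

Let $\cF_n$ be the space of square integrable functions $F_n(p,k_1,\dots,k_n)$ which are symmetric in the $k_j$, and let $\cF=\bigoplus_{n\ge0}\cF_n$. For $F=(F_n)\in\cF$, write $F_\perp=F-F_0$. On $\cF_n$, let $N=n$ and $K=k_1+\dots+k_n$. Define
\[
(A_+F)_n=\frac i{\sqrt n}\sum_{j=1}^nr(k_j)\,\delta_{k_j}F_{n-1}\big(p,(k_l)_{l\ne j}\big),\qquad A_-=-A_+^*.
\]
Between $\cF_n$ and $\cF_{n+1}$ these operators have norm at most $2\sigma\sqrt{n+1}$. They shift $p$ by bounded amounts. Hence the same bound holds, up to a constant, with any weight in $p$ whose values at points at distance at most $1$ are comparable. We call such weights \emph{moderate}. For $\xi\in\R^d$, set
\[
\cL=-N-ip\cdot(\xi+K)+A_++A_-.
\]

\begin{proposition}\label{prop:fock}
The problem $\partial_tF=\cL F$, $F(0)=(W_0(\xi,\cdot),0,0,\dots)$, has a solution which is $C^1$ in time for each of the norms $\norm{\jap p^j(N+1)^jF}$, and
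\[
F_0(t,p)=\E\,W_t(\xi,p).
\]
In particular $\norm{F_0(t)}_{L^1}\le1$.
\end{proposition}

From now on $F$ denotes this solution. Its dependence on $\xi$ is left implicit. Since $\int\delta_kf\,dp=0$, we have
\begin{equation}\label{eq:continuity}
\frac d{dt}\int F_0\,dp=-i\int p\cdot\xi\,F_0\,dp.
\end{equation}

\subsection{A priori estimates}

For a function $f$ of $p$, set
\[
q[f](p)=\Big(\int\frac{\hR(k)\,|\delta_kf(p)|^2}{1+(p\cdot k)^2}\,dk\Big)^{1/2},\qquad\cD(f)=\int q[f]^2dp.
\]
For $\lambda\ge1$ and $G\in\cF$, let $\norm G_{m,\lambda}=\lambda^{d/2}\norm{\jap{p/\lambda}^{2m}G}$. This norm is of order one for a probability density spread over momenta of size $\lambda$.

\begin{proposition}\label{prop:apriori}
Fix $m\in\mathbb N$ and $0<s_0<s_1$. For $\lambda\ge1$, let $J=[s_0\lambda^4,s_1\lambda^4]$, and assume that $|\xi|\le\min(1,s_1^{-1}\lambda^{-4})$. Then
\begin{equation}\label{eq:apriori}
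\sup_{t\in J}\norm{F(t)}_{m,\lambda}^2+\int_J\Big(\norm{F_\perp(t)}^2_{m,\lambda}+\lambda^d\cD(F_0(t))\Big)dt\lesssim1.
\end{equation}
Moreover, for every $j\ge0$, $|\xi|\le1$ and $0\le t\le1/|\xi|$,
\begin{equation}\label{eq:L1moments}
\int\jap p^j|F_0(t,p)|\,dp\lesssim(1+t)^{j/4}.
\end{equation}
\end{proposition}

Since $J$ has length of order $\lambda^4$, the component $F_\perp$ is on average smaller than $F_0$ by a factor $\lambda^{-2}$. This is why two correctors for the noise will be enough.

\subsection{Perturbed test functions}

Eliminating the noise produces the linear Boltzmann operator
\begin{equation}\label{eq:Q}
Q\phi(p)=2\int\hR(k)\,\frac{\phi(p+k)-\phi(p)}{1+(p\cdot k+|k|^2/2)^2}\,dk.
\end{equation}

\begin{proposition}\label{prop:noise}
In the setting of Proposition~\ref{prop:apriori}, let $[t_0,t_1]\subset J$. Let $\phi(t,p)$ and $\partial_t\phi(t,p)$ be continuous, with polynomial growth in $p$. Assume that, for some $M>0$ and a fixed $j\ge0$,
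\begin{equation}\label{eq:hypM}
q[\phi]+\lambda^{1/2}q[\partial_t\phi]\le M\lambda^{-1/2}\jap p^{1/2}\jap{p/\lambda}^j .
\end{equation}
Then
\[
\Big|\big[(\phi,F_0)\big]_{t_0}^{t_1}-\int_{t_0}^{t_1}\big((\partial_t+ip\cdot\xi+Q)\phi,F_0\big)\,dt\Big|\lesssim M\Big(1+\sqrt{\frac{t_1-t_0}\lambda}\Big).
\]
\end{proposition}

Combining this with an expansion of $Q$ at high momentum gives the next result. Fix $\eta\in\R^d$, take $\xi=\lambda^{-\beta}\eta$, and set
\[
u_\lambda(s,v)=\lambda^dF_0(\lambda^4s,\lambda v),\qquad
c_\eta(v)=\begin{cases}i\eta v,&d=1,\\ \kappa^{-1}(\eta\cdot v)^2|v|^3,&d\ge2.\end{cases}
\]
As $\beta>4$, the condition on $\xi$ in Proposition~\ref{prop:apriori} holds for large $\lambda$.

\begin{proposition}\label{prop:limit}
Fix $0<s_0<s_1$.
\begin{enumerate}
\item[(a)] For $\phi\in\cT$, uniformly in $s_0\le s\le s'\le s_1$, as $\lambda\to\infty$,
\[
\big(\phi,u_\lambda(s')-u_\lambda(s)\big)=\int_s^{s'}\big[(\cG\phi,u_\lambda)-(\phi,c_\eta u_\lambda)\big]\,ds''+O(\lambda^{-1/2}).
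\]
\item[(b)] Let $d\ge2$ and $\phi(v)=h(|v|)Y(v/|v|)$, where $h\in C_c^\infty(0,\infty)$ and $Y$ is a spherical harmonic of degree $l\ge1$. Then $(\phi,u_\lambda(s))\to0$, uniformly in $s\in[s_0,s_1]$.
\item[(c)] For arbitrary $\xi$ and $1\le t\le1/|\xi|$,
\[
\Big|1-\int F_0(t,p)\,dp\Big|\lesssim\begin{cases}|\xi|t^{5/4},&d=1,\\ |\xi|t+|\xi|^2t^{9/4},&d\ge2.\end{cases}
\]
\end{enumerate}
\end{proposition}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The evolution is linear and isometric, and the operator in the statement is unitary. By density, we may therefore assume that $\psi_0$ is a Schwartz function. Fix $\eta$ and a sequence $\lambda\to\infty$.

\emph{Compactness.} By~\eqref{eq:apriori}, $\jap v^{2m}u_\lambda(s)$ is bounded in $L^2$ for every $m$, locally uniformly in $s>0$. The test functions in Proposition~\ref{prop:limit}(a) and (b) span a dense subspace of $L^2(\R^d)$. For those in (a), the functions $s\mapsto(\phi,u_\lambda(s))$ are asymptotically equicontinuous. For those in (b), they tend to $0$. Hence, along a subsequence,
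\[
u_\lambda(s)\rightharpoonup u(s)\quad\text{in $L^2$, for every }s>0,
\]
where $u$ is weakly continuous with values in $\mathsf H$. The limit satisfies the same weighted bounds, and the convergence holds against all measurable functions of polynomial growth.

\emph{Finite energy.} A change of variables gives
\[
\lambda^{d+4}\cD(F_0(\lambda^4s))=\iint\hR(k)\,\frac{|\lambda\,\delta_{k/\lambda}u_\lambda(s,v)|^2}{\lambda^{-2}+(v\cdot k)^2}\,dk\,dv.
\]
By~\eqref{eq:apriori}, the integral of the left-hand side over $s\in[s_0,1]$ is bounded. On the right, restrict $k$ to a ball of radius at most $1$ on which $\hR$ is bounded below. For fixed $\epsilon>0$ and large $\lambda$, the denominator is at most $\epsilon^2+|v|^2$. Moreover $\lambda\delta_{k/\lambda}u_\lambda\to k\cdot\nabla u$ in the sense of distributions. Weak lower semicontinuity, followed by $\epsilon\to0$, shows that $u\in L^2(s_0,1;\mathsf V)$.

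\emph{The limit equation.} Let $c=c_\eta$ if $d=1$. If $d\ge2$, let $c=|\eta|^2|v|^5/(d\kappa)$, which is the spherical average of $c_\eta$. Since $u(s)\in\mathsf H$, Proposition~\ref{prop:limit}(a) gives
\[
\frac d{ds}(\phi,u)=-\mathfrak a(\phi,u)-(\phi,cu)
\]
for $\phi\in\cT$, and then for $\phi\in\mathsf V$ by density. Write $c_n=c\mathbf 1_{|v|\le n}$, and regard $(c-c_n)u\in L^2(s_0,1;\mathsf H)$ as a source term. Variational solutions of this linear equation are unique~\cite{LM}, so $u$ is given by Duhamel's formula for the Feynman--Kac semigroup with potential $c_n$. This semigroup equals its transpose, and it contracts $L^\infty$ because $\Re c_n\ge0$. Since $(c-c_n)u\to0$ in $L^1$, we obtain, for continuous compactly supported $\phi\in\mathsf H$,
\begin{equation}\label{eq:FK}
\int\phi\,u(1)\,dv=\int h(1-s_0,v)\,u(s_0,v)\,dv,\qquad h(s,v)=\E_v\Big[\phi(v_s)e^{-\int_0^sc(v_{s'})ds'}\Big].
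\end{equation}
Here $v_s$ stands for $\varrho_s$ if $d\ge2$. The function $h$ is bounded and continuous.

\emph{The initial condition.} By Proposition~\ref{prop:fock}, \eqref{eq:L1moments} and Proposition~\ref{prop:limit}(c),
\[
\norm{u(s_0)}_{L^1}\le1,\qquad\int|v|\,|u(s_0)|\,dv\lesssim s_0^{1/4},\qquad\Big|1-\int u(s_0)\,dv\Big|\lesssim s_0^{5/4}
\]
for $s_0\le1$. Letting $s_0\to0$ in~\eqref{eq:FK} gives $\int\phi\,u(1)\,dv=h(1,0)$. By Definition~\ref{def:limit}, and because $u(1)$ is radial if $d\ge2$, this means that
\begin{equation}\label{eq:final}
\int\phi(v)\,u(1,v)\,dv=\E\big[\phi(\mathbf v)e^{-i\eta\cdot\mathbf x}\big]
\end{equation}
for every continuous compactly supported $\phi$. This determines $u(1)$, so the whole family $u_\lambda(1)$ converges, and~\eqref{eq:final} extends to $\phi$ of polynomial growth. We conclude by taking $\lambda=t^{1/4}$ and $\phi(v)=e^{-iy\cdot v}$, and using~\eqref{eq:weyl} and L\'evy's continuity theorem.
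\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Part (i) follows from~\eqref{eq:final} with $\eta=0$ and $\phi(v)=|v|^a$, and from~\eqref{eq:density}.

For the position, we first obtain a ballistic bound, by the argument of~\cite{RS}. Identity~\eqref{eq:continuity} is the Fourier transform of
\[
\partial_t\E|\psi_t|^2+\operatorname{div}\E\Im(\overline{\psi_t}\nabla\psi_t)=0.
\]
For an integer $j\ge1$, let $m_j(t)=\E\norm{\jap x^j\psi_t}^2$, which is finite by Proposition~\ref{prop:wp}. We use the interpolation inequality
\[
\norm{\jap x^{j-1}\nabla\psi}\lesssim\norm{\jap x^j\psi}^{1-1/j}\norm{\psi}_{H^j}^{1/j};
\]
see~\cite{NP}. Together with H\"older's inequality and~\eqref{eq:L1moments} for $\xi=0$, it gives
\[
m_j'\lesssim m_j^{1-1/(2j)}\big(\E\norm{\psi_t}_{H^j}^2\big)^{1/(2j)}\lesssim m_j^{1-1/(2j)}(1+t)^{1/4}.
\]
Hence $m_j(t)\lesssim(1+t)^{5j/2}$. If $d=1$, this provides the uniform integrability needed for (ii).

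Let $d\ge2$, and let $z_t=t^{-9/8}|x|$, where $x$ has law $\E|\psi_t|^2dx$. Proposition~\ref{prop:limit}(c) bounds the characteristic function of $x$ near $0$. By the usual truncation inequality, for large $t$, $y\ge1$ and $\zeta=yt^{-1/8}$,
\[
\mathbb P(z_t>y)\lesssim t^{-1/8}y^{-1}+y^{-2}=y^{-2}(1+\zeta).
\]
The ballistic bound gives $\mathbb P(z_t>y)\lesssim\zeta^{-j}$ for every $j$. We use the first estimate if $\zeta\le1$. If $\zeta\ge1$, we use the geometric mean of the two, with weights $1-1/j$ and $1/j$. In both cases $\mathbb P(z_t>y)\lesssim y^{-2+2/j}$. Thus $\E z_t^a$ is bounded for every $a<2$, and (ii) follows from Theorem~\ref{thm:law}.

The lower bound in (iii) follows from Theorem~\ref{thm:law} and Fatou's lemma. The upper bound follows by interpolation between $\E z_t^a\lesssim1$, with $a$ close to $2$, and $\E z_t^4\lesssim t^{1/2}$.
\end{proof}

\section{Proof of the auxiliary results}\label{sec:proofs}

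\subsection{Dyson series}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
With or without truncation, the $n$-th Dyson term is an integral, over a simplex of volume $t^n/n!$, of vectors $U_nV(t_n)\cdots U_1V(t_1)U_0\psi_0$. The $U_l$ are deterministic contractions, made of free propagators and cutoffs.

By~\eqref{eq:spectral} and Wick's formula, the mean square norm of such a vector is a sum over $(2n-1)!!$ pairings. Each pairing is an integral against $\prod_l\hR(k_l)dk_l$ of an inner product in which every $V$ is replaced by a unitary operator $e^{\pm ik_l\cdot X}$, multiplied by time factors bounded by $1$. So the $n$-th term has root mean square norm at most
\[
\frac{(\sigma t)^n}{n!}\sqrt{(2n-1)!!}\;\norm{\psi_0}.
\]
This bound is summable and independent of $j$. The cutoffs converge strongly to the identity, so the first claim follows by dominated convergence.

Without cutoffs, a product of $n$ operators $e^{\pm ik_l\cdot X}$ and of free propagators of total duration $t$ is, up to a phase, $e^{it\Delta/2}$ composed with a phase space translation of size $O(n(1+t))$. A Schwartz seminorm therefore costs only a polynomial factor in $n$.
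\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fock}]
Define $F$ by the Dyson expansion in $A_++A_-$ around the contraction semigroup $e^{-t(N+ip\cdot(\xi+K))}$, which commutes with the weights. The $n$-th term belongs to $\cF_0\oplus\dots\oplus\cF_n$, and all its variables $k_l$ lie in the support of $r$. Its weighted norm is at most $(n+1)^j(C_jt)^n/\sqrt{n!}$, up to a constant. As $|K|\lesssim N$, the series and its time derivative converge in all the stated norms.

Now multiply the Dyson series of $\psi_t$ by its conjugate and merge the time orderings. This gives the Dyson series of~\eqref{eq:wigner}, which converges absolutely in mean in $L^1(dp)$. Take its expectation with Wick's formula. A pair of vertices at times $s<s'$, with momenta $k$ and $-k$, contributes:
\begin{itemize}
\item the weight $r(k)^2dk$;
\item the operator $i\delta_k$ at time $s$, and the operator $i\delta_{-k}=-i\delta_k$ at time $s'$;
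\item during $(s,s')$, a damping at rate $1$ and the replacement of $\xi$ by $\xi+k$ in the transport term.
\end{itemize}
In terms of the creation and annihilation operators of the symmetric Fock space,
\[
A_+=i\int r(k)\,\delta_k\,a^*(k)\,dk,\qquad A_-=-i\int r(k)\,\delta_k\,a(k)\,dk.
\]
The canonical commutation relations expand the $\cF_0$ component of the series for $F$ into a sum over the same pairings, with the same three contributions. Hence $F_0=\E W_t(\xi,\cdot)$.
\end{proof}

\subsection{A priori estimates}

We prove Proposition~\ref{prop:apriori} in four steps. Let $|\xi|\le1$. We may assume that $m>d$. Write $k$ for $k_1$, and $F_0^\pm=F_0(p\pm k/2)$. The first two equations of the system are
\begin{equation}\label{eq:two}
\begin{aligned}
\partial_tF_0&=-ip\cdot\xi F_0+A_-F_1,\\
\partial_tF_1&=-\big(1+ip\cdot(\xi+k)\big)F_1+A_+F_0+A_-F_2 .
\end{aligned}
\end{equation}

\subsubsection{A corrected weighted norm}

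Let $\omega=L+|p|^2/2$, $w=\omega^{2m}$ and $|G|_m=\norm{\omega^mG}$. The number $L\ge1$ is fixed at the end of this step, and until then constants do not depend on it. For bounded $k$,
\begin{equation}\label{eq:wdiff}
w(p\pm k/2)-w(p)=\pm m\,(p\cdot k)\,\omega^{2m-1}+O(\omega^{2m-1})=O(L^{-1/2}w).
\end{equation}
Since $A_-=-A_+^*$,
\[
\frac d{dt}|F|_m^2=-2|N^{1/2}F|_m^2+2\Re\sum_{n\ge0}\big(F_{n+1},[w,A_+]F_n\big).
\]
By~\eqref{eq:wdiff}, the terms with $n\ge1$ add up to $O(L^{-1/2})|N^{1/2}F|_m^2$. For the term $n=0$, introduce
\[
UF_0=m\,r(k)\,\omega^{2m-1}(F_0^++F_0^-).
\]
Then~\eqref{eq:wdiff} gives
\begin{equation}\label{eq:bad}
\big(F_1,[w,A_+]F_0\big)=-\big(F_1,i(p\cdot k)UF_0\big)+O\big(|F_1|_m|F_0|_{m-1}\big).
\end{equation}

The first term in~\eqref{eq:bad} is too large by a factor $|p|$, and we cancel it with a cross term. By~\eqref{eq:two},
\begin{align*}
\frac d{dt}(F_1,UF_0)={}&\big(F_1,i(p\cdot k)UF_0\big)+(A_+F_0,UF_0)+(F_1,UA_-F_1)\\
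&-(F_1,UF_0)+(A_-F_2,UF_0)+\big(F_1,i[p\cdot\xi,U]F_0\big).
\end{align*}
The second term is zero, because its integrand
\[
-im\,\hR(k)\,\omega^{2m-1}\,\overline{(F_0^+-F_0^-)}\,(F_0^++F_0^-)
\]
is odd in $k$. The third term is $O(L^{-1})|F_1|_m^2$. The commutator in the last term only produces the bounded factors $\mp k\cdot\xi/2$. Hence the three terms on the second line are $O(|F_\perp|_m|F_0|_{m-1})$.

Set $\mathcal B=|F|_m^2+2\Re(F_1,UF_0)$. The cross term is $O(L^{-1})|F|_m^2$. For $L$ large enough, Young's inequality gives
\begin{equation}\label{eq:B}
\tfrac12|F|_m^2\le\mathcal B\le2|F|_m^2,\qquad\mathcal B'+|F_\perp|_m^2\le C|F_0|_{m-1}^2.
\end{equation}

\subsubsection{Dissipation of the average}

Let $TF_0=(1+(p\cdot k)^2)^{-1}A_+F_0$. The operator $T$ is bounded, and
\[
(A_+F_0,TF_0)=\norm{(1-ip\cdot k)TF_0}^2=\cD(F_0),\qquad\norm{TF_0}^2\le\cD(F_0).
\]
By~\eqref{eq:two},
\begin{align*}
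\frac d{dt}(F_1,TF_0)={}&\cD(F_0)-\big(F_1,(1-ip\cdot k)TF_0\big)+(A_-F_2,TF_0)\\
&+(F_1,TA_-F_1)+\big(F_1,i[p\cdot\xi,T]F_0\big).
\end{align*}
Since $\norm{[p\cdot\xi,T]}\lesssim|\xi|$, the real part is at least
\[
\tfrac12\cD(F_0)-C\norm{F_\perp}^2-C|\xi|^2\norm{F_0}^2.
\]
On the other hand, $\frac d{dt}\norm F^2\le-2\norm{F_\perp}^2$. For a small enough $a>0$, the functional $\mathcal A=\norm F^2-a\Re(F_1,TF_0)$ therefore satisfies, for some $c_0>0$,
\begin{equation}\label{eq:A}
\tfrac12\norm F^2\le\mathcal A\le2\norm F^2,\qquad\mathcal A'+c_0\big(\norm{F_\perp}^2+\cD(F_0)\big)\le|\xi|^2\mathcal A.
\end{equation}

\subsubsection{A local Nash inequality}

We claim that, for $1\le\ell\le\rho$,
\begin{equation}\label{eq:nash}
\int_{|p|\le\rho}|f|^2dp\lesssim\rho^2\ell^2\,\cD(f)+\ell^{-d}\norm f_{L^1}^2.
\end{equation}
Choose $k_0\in(0,1]$ such that $\hR$ is bounded below on $\{|k|\le k_0\}$. Let $n=\lceil\ell/k_0\rceil$, and let $\tilde f(p)$ be the average of $f(p+nk)$ over this ball. Young's convolution inequality gives $\norm{\tilde f}^2\lesssim\ell^{-d}\norm f_{L^1}^2$. Moreover,
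\[
|f(p+nk)-f(p)|^2\le n\sum_{j=0}^{n-1}\big|\delta_kf\big(p+(j+\tfrac12)k\big)\big|^2.
\]
For $|p|\le\rho$, the points on the right lie in the ball of radius $3\rho$. There, the denominator in the definition of $\cD$ is at most $10\rho^2$. Averaging in $k$ and integrating in $p$ gives $\int_{|p|\le\rho}|f-\tilde f|^2\lesssim n^2\rho^2\cD(f)$, which proves~\eqref{eq:nash}.

\subsubsection{Conclusion}

By~\eqref{eq:B}, $\mathcal A$ and $\mathcal B$ are bounded on bounded time intervals, uniformly in $|\xi|\le1$. Let $1\le t\le1/|\xi|$ and $\widetilde{\mathcal B}=t^{-m}\mathcal B$. For every $\theta>0$,
\[
\omega^{2m-2}\le\theta t^{-1}\omega^{2m}+(t/\theta)^{m-1}.
\]
Taking $\theta$ small in this inequality and using~\eqref{eq:B}, we get
\begin{equation}\label{eq:Bt}
t\,\widetilde{\mathcal B}'\le-\frac m2\,\widetilde{\mathcal B}+C_1\mathcal A.
\end{equation}

Let $0<\epsilon<1<\Lambda$ and $t\ge(\Lambda/\epsilon)^4$. Apply~\eqref{eq:nash} to $F_0$, with $\rho=\Lambda t^{1/4}$ and $\ell=\epsilon t^{1/4}/\Lambda$, and recall that $\norm{F_0}_{L^1}\le1$. On $\{|p|>\rho\}$, use $\omega\ge\rho^2/2$. Since $\epsilon^2t\ge1$, we obtain
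\[
\mathcal A\le C_2\epsilon^2t\big(\norm{F_\perp}^2+\cD(F_0)\big)+C_2\Lambda^{-4m}\widetilde{\mathcal B}+C_{\epsilon,\Lambda}t^{-d/4},
\]
where $C_2$ depends neither on $\epsilon$ nor on $\Lambda$. Set $\gamma=c_0/(C_2\epsilon^2)$. As $t|\xi|^2\le1$, inequality~\eqref{eq:A} gives
\begin{equation}\label{eq:At}
t\,\mathcal A'\le-(\gamma-1)\mathcal A+\gamma C_2\Lambda^{-4m}\widetilde{\mathcal B}+\gamma C_{\epsilon,\Lambda}t^{-d/4}.
\end{equation}
Choose first $\epsilon$ so that $\gamma\ge1+C_1+m$, and then $\Lambda$ so that $\gamma C_2\Lambda^{-4m}\le m/4$. Adding~\eqref{eq:Bt} and~\eqref{eq:At},
\[
t\,(\mathcal A+\widetilde{\mathcal B})'\le-\frac m4(\mathcal A+\widetilde{\mathcal B})+Ct^{-d/4}.
\]
Since $m>d$, it follows that
\[
\norm{F(t)}^2\lesssim(1+t)^{-d/4},\qquad|F(t)|_m^2\lesssim(1+t)^{m-d/4},\qquad0\le t\le1/|\xi|.
\]

These bounds control the supremum in~\eqref{eq:apriori}. By interpolation, they also give $|F(t)|_{m-1}^2\lesssim(1+t)^{m-1-d/4}$. Integrating~\eqref{eq:B} and~\eqref{eq:A} over $J$ then yields
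\[
\int_J|F_\perp|_m^2\,dt\lesssim\lambda^{4m-d},\qquad\int_J\big(\norm{F_\perp}^2+\cD(F_0)\big)\,dt\lesssim\lambda^{-d},
\]
which completes the proof of~\eqref{eq:apriori}. Finally, \eqref{eq:L1moments} follows from the Cauchy--Schwarz inequality, with $\lambda=(1+t)^{1/4}$ and $2m>j+d/2$. \qed

\subsection{Construction of the perturbed test functions}

We repeatedly use the bound
\begin{equation}\label{eq:slab}
\sup_{a\in\R}\int\frac{\hR(k)}{1+(p\cdot k+a)^2}\,dk\lesssim\jap p^{-1},
\end{equation}
which holds because $\hR$ is bounded and compactly supported.

\subsubsection{The correctors for the noise}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
The adjoint of $\cL$ is $\cL^*=-N+ip\cdot(\xi+K)-A_+-A_-$. We solve the Poisson equations for $N-ip\cdot K$ in $\cF_1$ and $\cF_2$, by setting
\[
\Phi_1=C_1\phi=-\frac{A_+\phi}{1-ip\cdot k_1},\qquad\Phi_2=C_2\phi=-\frac{A_+\Phi_1}{2-ip\cdot(k_1+k_2)}.
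\]
Using $\delta_k^*=-\delta_k$ and the symmetry $k\mapsto-k$, we find
\[
-A_-\Phi_1=\int\hR(k)\,\delta_k\Big(\frac{\delta_k\phi}{1+(p\cdot k)^2}\Big)dk=Q\phi.
\]
Therefore $\Phi=\phi+\Phi_1+\Phi_2$ satisfies
\begin{equation}\label{eq:expansion}
(\partial_t+\cL^*)\Phi=(\partial_t+ip\cdot\xi+Q)\phi+\mathcal R,
\end{equation}
where
\[
\mathcal R=(\partial_t+ip\cdot\xi)(\Phi_1+\Phi_2)-(A_++A_-)\Phi_2
\]
has no component in $\cF_0$.

At fixed $p$, the norm of $\Phi_1$ in $L^2(dk_1)$ is $q[\phi](p)$. We claim that, for every moderate weight $g$,
\begin{equation}\label{eq:gain}
\norm{g\Phi_2}\lesssim\norm{g\jap p^{-1/2}\Phi_1}.
\end{equation}
Indeed, by symmetry,
\[
\norm{g\Phi_2}^2\lesssim\sum_\pm\iiint g(p)^2\,\frac{\hR(k_2)\,|\Phi_1(p\pm k_2/2,k_1)|^2}{1+(p\cdot(k_1+k_2))^2}\,dp\,dk_1\,dk_2.
\]
Substitute $p'=p\pm k_2/2$. As $k_1$ and $k_2$ are bounded, replacing $p$ by $p'$ in the weight and in the denominator costs only a constant factor. Integrating in $k_2$ with~\eqref{eq:slab} proves~\eqref{eq:gain}.

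Fix $m$ with $2m>j+2+d/2$. The norm dual to $\norm\cdot_{m,\lambda}$ is $\norm G_*=\lambda^{-d/2}\norm{\jap{p/\lambda}^{-2m}G}$. By~\eqref{eq:hypM} and~\eqref{eq:gain},
\[
\norm{\jap{p/\lambda}\Phi_1}_*\lesssim M,\qquad\norm{\jap{p/\lambda}\Phi_2}_*+\norm{\partial_t\Phi_1}_*+\norm{\partial_t\Phi_2}_*\lesssim M\lambda^{-1/2}.
\]
Since $|p\cdot\xi|\lesssim\lambda^{-3}\jap{p/\lambda}$, it follows that $\norm{\mathcal R}_*\lesssim M\lambda^{-1/2}$.

Now integrate $\frac d{dt}(\Phi,F)$ over $[t_0,t_1]$ and use~\eqref{eq:expansion}. By~\eqref{eq:apriori}, the boundary terms $(\Phi_1+\Phi_2,F)$ are $O(M)$, and
\[
\int_{t_0}^{t_1}|(\mathcal R,F_\perp)|\,dt\lesssim M\lambda^{-1/2}(t_1-t_0)^{1/2}\Big(\int_J\norm{F_\perp}_{m,\lambda}^2dt\Big)^{1/2}\lesssim M\sqrt{\frac{t_1-t_0}\lambda}.\qedhere
\]
\end{proof}

\subsubsection{The operator $Q$ at high momentum}

Call a smooth function $\phi$ a \emph{symbol of order $a$} if $|\partial^\alpha\phi|\le C_\phi\jap p^{a-|\alpha|}$ for $|\alpha|\le3$. The error terms below are bounded by fixed multiples of $C_\phi$.

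\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item[(i)] Let $d\ge2$, and let $\phi$ be a symbol of order $a$. Then $q[\phi]=O(\jap p^{a-3/2})$ and, for $|p|\ge1$,
\[
Q\phi=\frac\kappa{(d-1)|p|^3}\,\Delta_S\phi+O(|p|^{a-4}).
\]
\item[(ii)] Let $\phi$ be a symbol of order $0$, radial if $d\ge2$. Then, for $|p|\ge2$,
\[
q[\phi]=O(|p|^{-2}),\qquad Q\phi=\cG\phi+O(|p|^{-5}\log|p|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The claims are clear for bounded $p$. Let $p=\rho e_1$ with $\rho$ large, and write $k=(k_\parallel,k')$ and $z=p\cdot k+|k|^2/2$.

\emph{Two integrals.} For a polynomial $G$, let $\mu_G$ be the density of the image of $G\hR\,dk$ under
\[
k\mapsto y=z/\rho=k_\parallel+|k|^2/(2\rho).
\]
On the support of $\hR$, the map $k\mapsto(y,k')$ is a change of variables which depends smoothly on $1/\rho$. So $\mu_G$ is smooth in $(y,1/\rho)$, it is supported in a fixed interval, and $\mu_G=\mu_G^0+\rho^{-1}\mu_G^1+O(\rho^{-2})$, where
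\[
\mu_G^0(y)=\int(G\hR)(y,k')\,dk',\qquad\mu_G^1=-\tfrac12\partial_y\mu^0_{|k|^2G}.
\]
Since $\mu_G(y)+\mu_G(-y)-2\mu_G(0)=O(y^2)$,
\begin{equation}\label{eq:I0}
\int\frac{G\hR}{1+z^2}\,dk=\int\frac{\mu_G(y)}{1+\rho^2y^2}\,dy=\frac\pi\rho\,\mu_G^0(0)+O(\rho^{-2}).
\end{equation}
For $G=1$, the function $\mu_1^0$ is even and $\mu_1^1$ is odd. As $\hR$ is radial,
\[
\int\frac{\mu_1^1(y)}y\,dy=-\frac12\int\big(2\hR+k\cdot\nabla\hR\big)\,dk=\frac{(d-2)\sigma^2}2.
\]
Consequently,
\begin{equation}\label{eq:I1}
\int\frac{z\,\hR}{1+z^2}\,dk=\int\frac{\rho y\,\mu_1(y)}{1+\rho^2y^2}\,dy=\frac{(d-2)\sigma^2}{2\rho^2}+O(\rho^{-3}\log\rho).
\end{equation}

\emph{Proof of (i).} The bound on $q[\phi]$ follows from $\delta_k\phi=O(\rho^{a-1})$ and~\eqref{eq:slab}. Expand $\phi(p+k)$ to second order in~\eqref{eq:Q}. By~\eqref{eq:I0}, the remainder contributes $O(\rho^{a-4})$. Using $k_\parallel=(z-|k|^2/2)/\rho$, the symmetry in $k'$, \eqref{eq:I0} and~\eqref{eq:I1}, we get
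\begin{align*}
\int\frac{k\,\hR}{1+z^2}\,dk&=-\frac\kappa{2\rho^2}\,e_1+O(\rho^{-3}),\\
\int\frac{k\otimes k\,\hR}{1+z^2}\,dk&=\frac\kappa{(d-1)\rho}\,(I-e_1\otimes e_1)+O(\rho^{-2}).
\end{align*}
The claim follows, because at the point $\rho e_1$ we have
\[
\rho^{-2}\Delta_S\phi=\sum_{j\ge2}\partial_j^2\phi-(d-1)\rho^{-1}\partial_1\phi.
\]

\emph{Proof of (ii).} Near $p$, write $\phi=g(|p|^2/2)$, where $g^{(j)}=O(\rho^{-2j})$ for $j\le3$. If $d=1$, this is done on the half-line containing $p$. Then $\delta_k\phi=O(\rho^{-2}|p\cdot k|)$, which gives the bound on $q[\phi]$. Moreover,
\[
\phi(p+k)-\phi(p)=g'z+\tfrac12g''z^2+O(\rho^{-6}|z|^3),\qquad z=O(\rho).
\]
By~\eqref{eq:I0}, $\int z^2(1+z^2)^{-1}\hR\,dk=\sigma^2+O(\rho^{-1})$. Together with~\eqref{eq:I1}, this gives
\[
Q\phi=\sigma^2\big(g''+(d-2)\rho^{-2}g'\big)+O(\rho^{-5}\log\rho).
\]
The main term is $\cG\phi$.
\end{proof}

\subsubsection{The corrector for the direction and the mixed correctors}

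Let $d\ge2$, and let $\phi$ be a radial symbol of order $0$. The transport term $ip\cdot\xi\,\phi$ is a spherical harmonic of degree one on each sphere. We remove it with the corrector
\begin{equation}\label{eq:phiprime}
\phi'(p)=i\kappa^{-1}(p\cdot\xi)\jap p^3\phi(p).
\end{equation}
This is a symbol of order $4$, with constant $O(|\xi|)$, and $\Delta_S\phi'=-(d-1)\phi'$. By Lemma~\ref{lem:Q}(i), $Q\phi'=-ip\cdot\xi\,\phi+O(|\xi|)$ on all of $\R^d$. Hence
\begin{equation}\label{eq:combined}
(ip\cdot\xi+Q)(\phi+\phi')=Q\phi-\kappa^{-1}(p\cdot\xi)^2\jap p^3\phi+O(|\xi|).
\end{equation}
The same lemma gives $q[\phi']\lesssim|\xi|\jap p^{5/2}$. So, for every $\lambda\ge1$,
\begin{equation}\label{eq:Mprime}
\phi'\text{ satisfies~\eqref{eq:hypM} with }j=2\text{ and }M=O(|\xi|\lambda^{5/2}).
\end{equation}
Applying Proposition~\ref{prop:noise} to $\phi+\phi'$ amounts to using the test function announced in the introduction, with its mixed correctors $C_1\phi'$ and $C_2\phi'$.

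\begin{proof}[Proof of Proposition~\ref{prop:limit}]
(a) The functions $\phi_\lambda(p)=\phi(p/\lambda)$ are symbols of order $0$, uniformly in $\lambda$. For large $\lambda$, both $q[\phi_\lambda]$ and $Q\phi_\lambda$ are supported in an annulus where $|p|$ is comparable to $\lambda$. By Lemma~\ref{lem:Q}(ii), $\phi_\lambda$ satisfies~\eqref{eq:hypM} with $M=O(\lambda^{-2})$, and
\[
\lambda^4(Q\phi_\lambda)(\lambda v)=\cG\phi(v)+O(\lambda^{-1}\log\lambda).
\]

If $d=1$, then $\lambda^4ip\xi=i\eta v=-\overline{c_\eta(v)}$ at $p=\lambda v$. We apply Proposition~\ref{prop:noise} to $\phi_\lambda$ on $[\lambda^4s,\lambda^4s']$. The error is $O(\lambda^{-2}\lambda^{3/2})$, and the claim follows since $\norm{F_0}_{L^1}\le1$.

If $d\ge2$, we apply it to $\phi_\lambda+\phi_\lambda'$. As $\xi=\lambda^{-9/2}\eta$, \eqref{eq:Mprime} gives again $M=O(\lambda^{-2})$. Moreover $\phi'_\lambda=O(\lambda^{-1/2})$ uniformly, and by~\eqref{eq:combined},
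\[
\lambda^4\big[(ip\cdot\xi+Q)(\phi_\lambda+\phi_\lambda')\big](\lambda v)=\cG\phi(v)-c_\eta(v)\phi(v)+O(\lambda^{-1/2}).
\]
This proves (a).

(b) Let $\nu(v)=\kappa\,l(l+d-2)/((d-1)|v|^3)$, which is bounded below by some $\nu_0>0$ on the support of $\phi$. Fix $\tau>0$, and set $t_1=\lambda^4s$ and $t_0=t_1-\tau\lambda^3$. On $[t_0,t_1]$, consider
\[
\widetilde\phi(t,p)=\exp\big(\lambda^{-3}(t-t_1)\,\nu(p/\lambda)\big)\,\phi(p/\lambda).
\]
In the following estimates, the constants depend on $\tau$. By Lemma~\ref{lem:Q}(i), $(\partial_t+Q)\widetilde\phi=O(\lambda^{-4})$, and~\eqref{eq:hypM} holds with $M=O(\lambda^{-3/2})$. Also $ip\cdot\xi\,\widetilde\phi=O(\lambda^{-7/2})$. Proposition~\ref{prop:noise}, with $s_0/2$ in place of $s_0$, gives
\[
(\phi,u_\lambda(s))=\big(\widetilde\phi(t_0),F_0(t_0)\big)+O(\lambda^{-1/2}).
\]
The first term on the right has modulus at most $e^{-\nu_0\tau}\norm\phi_\infty$. Let $\lambda\to\infty$, and then $\tau\to\infty$.

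(c) By~\eqref{eq:weyl}, $\int F_0(0)\,dp=1+O(|\xi|)$. If $d=1$, the claim follows from~\eqref{eq:continuity} and~\eqref{eq:L1moments}. If $d\ge2$, the same argument shows that $\int F_0\,dp=1+O(|\xi|)$ at times $t\le1$.

For $1\le t\le1/|\xi|$, take $\phi=1$ in~\eqref{eq:phiprime}, and apply Proposition~\ref{prop:noise} to $1+\phi'$ on $[t/2,t]$, with $\lambda=t^{1/4}$. By~\eqref{eq:Mprime}, the error is $O(|\xi|\lambda^{5/2}\lambda^{3/2})=O(|\xi|t)$. By~\eqref{eq:L1moments}, the boundary terms $(\phi',F_0)$ are also $O(|\xi|t)$. By~\eqref{eq:combined} and~\eqref{eq:L1moments}, the time integral is $O(|\xi|t+|\xi|^2t^{9/4})$. Thus
\[
\Big|\int F_0(t)\,dp-\int F_0(t/2)\,dp\Big|\lesssim|\xi|t+|\xi|^2t^{9/4}.
\]
Summing this inequality over $t,t/2,t/4,\dots$ proves (c).
\end{proof}

\end{document}
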